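\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Linear series of low degree on abelian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

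\begin{document}

\begin{abstract}
Let $f\colon C \to X$ be a degree $k$ abelian cover of complex curves, with arbitrary ramification. We prove that every base point free linear series on $C$ whose degree is small compared to $k$ is cut out by theta functions on the associated cover of the generalized Jacobian of $X$. This determines the gonality of every abelian cover up to a factor depending only on the genus of $X$, and determines it asymptotically whenever it is $o(k)$. For almost all cyclic covers of $\pp^1$ of prime degree with a given number of branch points, it determines the gonality exactly. No generality is assumed of $X$ or of the branch points.
\end{abstract}

\maketitle

\section{Introduction}

The linear series on a curve $C$ are recorded by its Brill-Noether loci $W^r_d(C)$, which parametrize degree $d$ line bundles having at least $r+1$ independent sections. The first question about them is to find the \textit{gonality} $\gon(C)$, the least $d$ for which $W^1_d(C)$ is non-empty. When $C$ is a general cover of $\pp^1$, the dimensions of all these loci are known by work of Pflueger \cite{Pf} and Jensen-Ranganathan \cite{JR}.

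Much less is known for a Galois cover $f\colon C \to X$ with abelian group, even for a superelliptic curve $y^k = \prod (x-a_i)^{m_i}$. If $k$ is prime and there are at least $2k$ branch points, the Castelnuovo-Severi inequality shows that such a curve has gonality $k$. With fewer branch points the gonality can be far smaller. Abelian covers of $\pp^1$ with three branch points lie on toric surfaces, where gonality was computed by Kawaguchi \cite{Ka} and Castryck-Cools \cite{CC}. Generalized Fermat curves are complete intersections, so Lazarsfeld's bound \cite[Exercise 4.12]{La} applies to them. For generic cyclic covers, Schwarz \cite{Sc} proved non-existence results in terms of the Brill-Noether number.

For an arbitrary cover, the usual tool is the Li-Yau inequality \cite{LY}, which bounds gonality from below using the first eigenvalue of the Laplacian (see \cite{Ab, EHK}). Large abelian covers have small eigenvalues, however. Along the cyclic covers defined by a fixed surjection $H_1(X,\zz) \to \zz$, this bound tends to zero. How does gonality actually grow in abelian covers, and where do the pencils of low degree come from? This paper answers both questions, for all abelian covers of all curves.

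We work over $\cc$. Let $f\colon C \to X$ be a Galois cover of smooth connected projective curves, with abelian group $G$ of order $k \geq 2$. Let $h$ be the genus of $X$ and $(J,\theta)$ its Jacobian. Fix a non-empty set $\Sigma = \{a_1,\ldots,a_b\} \subset X$ containing the branch points, and let $e_i$ be the ramification index over $a_i$. We attach to $f$ an abelian variety and a lattice.

The maximal unramified subcover of $f$ is pulled back from an isogeny $\rho\colon A \to J$, so there is a map $\alpha\colon C \to A$. A line bundle $M$ on $A$ has class $\rho^*\beta$ for a unique $\beta \in \NS(J)_\qq$. Let $\beta_1,\ldots,\beta_h$ be the eigenvalues of the Hermitian form $\beta$ relative to $\theta$, and set
\[\tr M := \sum \beta_j \qquad \text{and} \qquad \|M\|^2 := \sum \beta_j^2.\]
Next, let $\Lambda$ be the group of vectors $v \in \qq^b$ with $\sum v_i = 0$ such that
\begin{equation} \label{defv}
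\Div(y) = f^*\Big(\sum v_i a_i - Q\Big)
\end{equation}
for some $G$-eigenfunction $y \in \cc(C)^*$ and some integral divisor $Q$ on $X$. The class of $Q$ in $\Pic^0(X) = \Pic^0(J)$ pulls back to a line bundle $P_v \in \Pic^0(A)$. The function $y$ defines a rational section $y^v$ of $\alpha^*P_v$ with divisor $\sum v_i f^*a_i$, which we call a \textit{monomial}.

Given $M \in \Pic(A)$ and $c = (c_1,\ldots,c_b)$ with $c_i \in \frac{1}{e_i}\zz$, we define a \textit{standard line bundle} and its space of \textit{theta functions} by
\[N(M,c) := \alpha^*M \otimes \O_C\Big(\sum c_i f^*a_i\Big), \qquad
\Theta(M,c) := \bigoplus_{\substack{v \in \Lambda \\ v_i + c_i \geq 0 \text{ for all } i}} H^0(A, M \otimes P_v^{-1}) \cdot y^v.\]
Theta functions restrict to sections of $N(M,c)$. By Poincar\'e's formula,
\[\deg N(M,c) = k \cdot t(M,c), \qquad \text{where} \qquad t(M,c) := \tr M + \sum c_i.\]
The invariants that govern low degree series on $C$ are
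\[\lambda_r := \min\{t(M,c) : \dim \Theta(M,c) \geq r+1\}.\]

When $X = \pp^1$, the variety $A$ is a point and monomials are rational functions. Define the \textit{width} of a finite set $S \subset \Lambda$ to be $-\sum_i \min_{v \in S} v_i$. Then $\lambda_r$ is the least width of a set of $r+1$ lattice points. In particular,
\[\lambda_1 = \min_{0 \neq v \in \Lambda} \ \frac{1}{2}\sum |v_i|,\]
and $k\lambda_1$ is the least degree of a non-constant monomial.

\begin{Example} \label{first}
For $a \neq 0,1$, let $C$ be the genus $100$ curve
\[y^{101} = x(x-1)^5(x-a)^{25}.\]
The functions $x$ and $y$ have degrees $101$ and $31$. The monomial $y^{20}/((x-1)(x-a)^5)$ has orders $(20,-1,-5,-14)$ over $(0,1,a,\infty)$, so it has degree $20$. We shall see in Example \ref{second} that $\gon(C) = 20$ for every value of $a$, and that this monomial gives the only $g^1_{20}$.
\end{Example}

Our main result says that every moving line bundle of low degree is close to a standard one. Set $\epsilon = 1/2$ if $h \leq 1$, and $\epsilon = 1/h^2$ if $h \geq 2$.

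\begin{theorem} \label{main}
Let $f\colon C \to X$ be an abelian cover of degree $k$, and let $L$ be a base point free line bundle on $C$ of degree $0 < d < k/4$. Then $L \cong N(M,c)(-B)$ for some standard line bundle and some effective divisor $B$, where $t = t(M,c)$ satisfies
\[t < 1/2 \qquad \text{and} \qquad \deg B \leq k\,(t^2 - \|M\|^2).\]
If $d < k\epsilon(1-\epsilon)$, then $t < \epsilon$, and $H^0(C,L)$ is the space of theta functions in $\Theta(M,c)$ that vanish on $B$.
\end{theorem}

\begin{Corollary} \label{gon}
If $\lambda_1 < \epsilon$, then
\[k\lambda_1(1-\lambda_1) \leq \gon(C) \leq k\lambda_1.\]
If $\lambda_1 \geq \epsilon$, then $k\epsilon(1-\epsilon) \leq \gon(C) \leq k \gon(X)$.
\end{Corollary}

Thus, along any sequence of abelian covers of curves of a fixed genus, $\gon(C)/k \to 0$ if and only if $\lambda_1 \to 0$, and in that case $\gon(C) \sim k\lambda_1$.

\begin{remark}
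The lower bound is attained. Let $C \to \pp^1$ be the maximal abelian cover of exponent $\ell \geq 2$ branched at $b \geq 3$ points, so $k = \ell^{b-1}$ and $\lambda_1 = 1/\ell$. This curve covers the plane Fermat curve with degree $\ell^{b-3}$, so its gonality is $(\ell-1)\ell^{b-3} = k\lambda_1(1-\lambda_1)$. Our method gives no information about series of degree at least $k/4$.
\end{remark}

\vspace{.1in}
\noindent
\textbf{Main steps of the proof.}
\begin{enumerate}
\item As in geometric class field theory \cite{Se}, $f$ extends to an abelian cover $Z$ of a large symmetric power $X^{(n)}$. The curve $C$ is a transverse intersection of $n-1$ numerically equivalent divisors in $Z$.
\item A dense open subset of $Z$ is an affine bundle over a semiabelian variety. It follows that all line bundles on $Z$ restrict to standard line bundles on $C$.
\item A pencil of degree less than $k/4$ defines a rank $2$ bundle on the blow up of $Z$ along $C$ which violates Bogomolov's inequality. Its destabilizing quotient supplies $N(M,c)$. This step adapts Lazarsfeld's argument for complete intersections in projective space \cite[Exercise 4.12]{La}, which builds on Reider's method \cite{Re} and was developed further in \cite{HLU}.
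\item The Hodge index theorem forces $M$ to be small. For small $M$, Kodaira vanishing shows that all sections of $N(M,c)$ are theta functions.
\end{enumerate}
\vspace{.1in}

Theorem \ref{main} also controls Brill-Noether loci of higher rank.

\begin{Corollary} \label{bn}
Let $r \geq 1$ and $d < k\epsilon(1-\epsilon)$. If $d \geq k\lambda_r$, then $W^r_d(C)$ is non-empty. Conversely, if $W^r_d(C)$ is non-empty, then $\lambda_r < \epsilon$ and $d \geq k\lambda_r(1-\lambda_r)$. If it is non-empty and $d \leq 3k/16$, then
\[d - k\lambda_r \ \leq \ \dim W^r_d(C) \ \leq \ d - k\lambda_r + 2k\lambda_r^2 + h.\]
\end{Corollary}

For unramified covers of a curve whose Jacobian has Picard number one, the answer depends only on topology.

\begin{Corollary} \label{etale}
Suppose that $f$ is unramified, $h \geq 2$, and $\NS(J) = \zz\theta$. Let $\nu$ be the largest integer dividing the intersection form on the kernel of $H_1(X,\zz) \to G$. Then $\lambda_1 = 2h/\nu$ if $k = \nu^h$, and $\lambda_1 = h/\nu$ otherwise. Moreover:
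\begin{enumerate}
\item If $G = H_1(X,\zz/\ell)$ and $\ell^2 > 2h^3$, then
\[2h\ell^{2h-2} - 4h^2\ell^{2h-4} \leq \gon(C) \leq 2h\ell^{2h-2}.\]
\item If $G$ is cyclic, then $\gon(C) \geq k/4$.
\end{enumerate}
\end{Corollary}

Finally, for superelliptic curves the error term is almost always absent. For $k$ prime, a \textit{type} is a tuple $(m_1,\ldots,m_b)$ of non-zero residues modulo $k$ with sum zero.

\begin{theorem} \label{exact}
Fix $b \geq 3$ and let $k$ be prime. For all but a proportion $O_b(k^{-1/(b-1)})$ of the types, the following holds. For every choice of distinct points $a_1,\ldots,a_b$, the curve $y^k = \prod(x-a_i)^{m_i}$ has gonality exactly $k\lambda_1$, and each pencil of that degree is given by a monomial.
\end{theorem}

Section \ref{standard} computes the sections of standard line bundles and deduces the three corollaries from Theorem \ref{main}. In Section \ref{ambient}, we construct $Z$ and study intersection numbers on its blow up. Theorem \ref{main} is proved in Section \ref{instability}, and Theorem \ref{exact} in Section \ref{exactness}.

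\section{Standard line bundles} \label{standard}

Let $U = X \setminus \Sigma$ and fix a base point $o \in U$, which defines a map $X \to J$. Let $I \subset G$ be the subgroup generated by the inertia groups. Then $X' = C/I$ is the maximal unramified subcover, and $X' = X \times_J A$. We write $\alpha'\colon X' \to A$ for the projection and $F_i$ for the fiber of $X'$ over $a_i$. Let $\Lambda_0 \subset \Lambda$ be the lattice of integer vectors with sum zero.

\begin{Lemma} \label{lattice}
Sending $v$ to the character by which $I$ acts on $y$ in \eqref{defv} gives an isomorphism $\Lambda/\Lambda_0 \cong \Hom(I,\cc^*)$. The line bundle $P_v$ depends only on $v$.
\end{Lemma}
\begin{proof}
The inertia group at $a_i$ acts faithfully on the cotangent line at a point over $a_i$. It therefore fixes $y$ if and only if $v_i \in \zz$. Applying this to ratios of eigenfunctions shows that the map is well defined and injective. Every character of $I$ extends to $G$, and so is the character of an eigenfunction $y$. The divisor of $y$ is the pullback of a $\qq$-divisor that is integral away from $\Sigma$. It has the form \eqref{defv}, and adding a multiple of $a_1$ to $Q$ arranges that $\sum v_i = 0$. This proves surjectivity.

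Two choices of $y$ for the same $v$ have ratio in $\cc(X')$, so the two choices of $Q$ are linearly equivalent on $X'$. Since $H_1(X',\zz) \to H_1(A,\zz)$ is surjective, $\Pic^0(A) \to \Pic^0(X')$ is injective. Hence the two choices give the same $P_v$.
\end{proof}

For $p \in X$, let $H_p \subset X^{(n)}$ be the divisor of those effective divisors that contain $p$. The $H_p$ share a numerical class $H$, which is ample \cite[\S VII.2]{ACGH}. We often use the same letter for a class and its pullbacks.

\begin{Lemma} \label{restrict}
If $\|M\| < \epsilon$, then $H^0(A,M) \to H^0(X',\alpha'^*M)$ is an isomorphism.
\end{Lemma}
\begin{proof}
This is clear for $h \leq 1$, so suppose $h \geq 2$. Let $u_1,\ldots,u_n\colon X^n \to J$ be the maps given by the $n$ factors. The parallelogram law gives
\[(u_1 + \cdots + u_n)^*\theta + \sum_{i<j}(u_i-u_j)^*\theta \equiv n\sum_i u_i^*\theta \equiv nhH.\]
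Hence $nhH - \theta$ is nef on $X^{(n)}$.

Consider the \'etale covers $X'_n = X^{(n)} \times_J A$ for $1 \leq n \leq h$. Adding the point $o$ embeds $X'_{n-1}$ in $X'_n$ as the pullback of $H_o$. Let $s = \|M\|$, so that $snh < 1$. On $X'_n$ we have
\[H - M \equiv (1-snh)H + s(nhH-\theta) + (s\theta - M).\]
The first term is ample and the other two are nef. By Kodaira vanishing, $M(-X'_{n-1})$ has no $H^0$ or $H^1$ on $X'_n$ for $2 \leq n \leq h$. Restriction therefore identifies $H^0(X'_h,M)$ with $H^0(X'_1,M)$. To conclude, note that $X'_1 = X'$ and that $X'_h \to A$ is a birational morphism of smooth projective varieties.
\end{proof}

\begin{Lemma} \label{sections}
If $\|M\| < \epsilon$ and $t(M,c) < \epsilon$, then $\Theta(M,c) \to H^0(C,N(M,c))$ is an isomorphism.
\end{Lemma}
\begin{proof}
Since $|\tr M| \leq \sqrt{h}\,\|M\|$ and $\epsilon(1+\sqrt h) \leq 1$, we have $\tr M < 1$ and $\sum c_i < 1$.

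The group $I$ acts on $H^0(C,N(M,c))$, because $\alpha$ factors through $X'$. Fix a character of $I$, and let $v$ represent the corresponding coset in $\Lambda/\Lambda_0$. Dividing an eigenvector by $y^v$ gives an $I$-invariant rational section, so the eigenspace is
\begin{equation} \label{eigen}
H^0\Big(X',\ \alpha'^*(M \otimes P_v^{-1}) \otimes \O\Big(\sum \lfloor v_i + c_i \rfloor F_i\Big)\Big) \cdot y^v.
\end{equation}
The integer $j = \sum \lfloor v_i + c_i \rfloor$ depends only on the coset, and $j \leq \sum c_i < 1$.

If $j < 0$, the line bundle in \eqref{eigen} has degree $|G/I|(\tr M + j) < 0$, so the eigenspace vanishes. In this case no vector of the coset has all $v_i + c_i \geq 0$. If $j = 0$, exactly one vector of the coset has all $v_i + c_i \geq 0$, and for this vector all the floors are zero. Lemma \ref{restrict} then identifies \eqref{eigen} with $H^0(A,M \otimes P_v^{-1}) \cdot y^v$.
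\end{proof}

We now deduce the corollaries, taking Theorem \ref{main} for granted.

\begin{proof}[Proof of Corollaries \ref{gon} and \ref{bn}]
If $\Theta(M,c) \neq 0$, then $M$ is nef and $\sum c_i \geq 0$, so $\|M\| \leq \tr M \leq t(M,c)$. Thus, if $\lambda_r < \epsilon$, Lemma \ref{sections} provides a line bundle of degree $k\lambda_r$ with at least $r+1$ sections. Adding base points shows that $W^r_d(C)$ is non-empty for $d \geq k\lambda_r$, of dimension at least $\min\{d - k\lambda_r, g\}$, where $g$ is the genus of $C$.

This is the stated lower bound on the dimension whenever $d \leq g$. (For $d > g$ the lower bound in Corollary \ref{bn} is to be read, as usual, as its minimum with $g$.)

Conversely, let $d < k\epsilon(1-\epsilon)$ and write a member of $W^r_d(C)$ as $L(F)$, where $F$ is its base locus. By Theorem \ref{main}, $L \cong N(M,c)(-B)$ with $\dim \Theta(M,c) \geq r+1$. Hence $\lambda_r \leq t < \epsilon$, and
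\[d \geq kt - \deg B \geq kt(1-t) \geq k\lambda_r(1-\lambda_r).\]
Taking $r = 1$ gives the lower bounds in Corollary \ref{gon}. The bound $k\gon(X)$ comes from pulling back a pencil on $X$.

It remains to bound the dimension from above. There are countably many choices for $c$, for $\deg B$, and for the numerical class of $M$. For each choice, the line bundles $N(M,c)(F-B)$ form a family of dimension at most
\[h + \deg B + \deg F = h + d - kt + 2\deg B \leq h + d - k(t - 2t^2).\]
If $d \leq 3k/16$ then $t \leq 1/4$. The function $t - 2t^2$ is increasing on $[0,1/4]$ and $t \geq \lambda_r$, so the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{etale}]
Take $\Sigma$ to be one point. Then $\Lambda = 0$ and $c \in \zz$, and $\Theta(M,c) = H^0(A,M)$ for $c \geq 0$. The group $H_1(A,\zz)$ is the kernel of $H_1(X,\zz) \to G$, so $\NS(A)$ is generated by $\rho^*\theta/\nu$. If $M$ is $j > 0$ times this generator, then
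\[\tr M = jh/\nu \qquad \text{and} \qquad h^0(A,M) = k(j/\nu)^h.\]
This gives the value of $\lambda_1$. In case (1) we have $\nu = \ell^2$ and $k = \nu^h$, so $\lambda_1 = 2h/\ell^2 < \epsilon$ and Corollary \ref{gon} applies.

In case (2), the map $H_1(X,\zz) \to G$ lifts to a surjection onto $\zz$. Since $h \geq 2$, its kernel contains two classes with intersection number $1$, so $\nu = 1$. Suppose $\gon(C) < k/4$. Theorem \ref{main} gives $(M,c)$ with $\|M\| \leq t$ and $0 < t < 1/2$. Then $M$ is numerically trivial, so $t = c$ is an integer, a contradiction.
\end{proof}

\section{The ambient variety and its intersection numbers} \label{ambient}

We recall the following facts about the generalized Jacobian $J_\Sigma$ (see \cite[Ch.~V]{Se}). It parametrizes degree $0$ line bundles on $X$ with a trivialization along $\Sigma$. It is an extension of $J$ by a torus, and the map $U \to J_\Sigma$ given by $p \mapsto p - o$ is an isomorphism on $H_1(-,\zz)$. Consequently,
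\[C^\circ := f^{-1}(U) = U \times_{J_\Sigma} \A\]
for an isogeny of semiabelian varieties $\A \to J_\Sigma$ with kernel $G$. The image of $H_1(\A,\zz)$ in $H_1(X,\zz)$ is the kernel of the map to $G/I$. Hence the abelian quotient of $\A$ is $A$.

Fix $n \geq 2h + b + 2$ and distinct points $p_1,\ldots,p_{n-1} \in U$. Consider the map
\[U^{(n)} \to J_\Sigma, \qquad \Delta \mapsto \Delta - o - p_1 - \cdots - p_{n-1}.\]
A fiber consists of the sections of a degree $n$ line bundle that take prescribed non-zero values along $\Sigma$. Since $n - b > 2h-2$, the map is a torsor under a vector bundle. Define
\[Z^\circ := U^{(n)} \times_{J_\Sigma} \A.\]
This is a connected \'etale $G$-cover of $U^{(n)}$. Let $\pi\colon \overline{Z} \to X^{(n)}$ be the normalization of $X^{(n)}$ in $Z^\circ$. It factors through $X^{(n)} \times_J A$, so the map $Z^\circ \to A$ extends to $\overline Z$.

\begin{Lemma} \label{geometry}
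The divisors $\pi^*H_{p_1},\ldots,\pi^*H_{p_{n-1}}$ meet transversely in a copy of $C$, along which $\overline Z$ is smooth. Each $\pi^{-1}(H_{a_i})$ is irreducible, and with its reduced structure it cuts out the divisor $\frac{1}{e_i}f^*a_i$ on $C$.
\end{Lemma}
\begin{proof}
The divisor $H_p$ is a copy of $X^{(n-1)}$, on which $H_q$ restricts to $H_q$ for $q \neq p$. Thus the $H_{p_j}$ and $H_{a_i}$ together have simple normal crossings. The intersection of the $H_{p_j}$ is the curve $X + p_1 + \cdots + p_{n-1}$, which we identify with $X$. It meets $H_{a_i}$ only at $a_i$.

The map $\pi$ is \'etale over $U \subset X$, with preimage $C^\circ$. Near $a_i$, choose analytic coordinates $z,z_1,\ldots,z_{n-1}$ defining $H_{a_i},H_{p_1},\ldots,H_{p_{n-1}}$. Each branch of $\overline Z$ is then given by $z = w^{e_i}$. This proves everything except irreducibility.

Addition in $\A$, followed by a translation, gives a map $(C^\circ)^n \to Z^\circ$ over $U^{(n)}$. It extends to a finite surjection $C^n \to \overline Z$, which is invariant under permutations and under $(\sigma,\sigma^{-1},1,\ldots,1)$ for $\sigma \in G$. The set $\pi^{-1}(H_{a_i})$ is the union of the images of $\{q\} \times C^{n-1}$ for $q \in f^{-1}(a_i)$. Since $G$ is transitive on $f^{-1}(a_i)$, these images coincide.
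\end{proof}

Let $Z \to \overline Z$ be a projective resolution that is an isomorphism over the smooth locus. It contains both $Z^\circ$ and $C$, and it has a map $\gamma\colon Z \to A$ extending $\alpha$.

\begin{Lemma} \label{pic}
Every line bundle on $Z$ has the form $\gamma^*M(\Gamma)$, where $M \in \Pic(A)$ and $\Gamma$ is a divisor supported on $Z \setminus Z^\circ$. Its restriction to $C$ is $N(M,c)$ for some $c$.
\end{Lemma}
\begin{proof}
The maps $Z^\circ \to \A$ and $\A \to A$ are Zariski locally trivial, with fibers an affine space and a torus respectively. All three varieties are smooth, so $\Pic(A) \to \Pic(Z^\circ)$ is surjective. This is the first claim. The exceptional divisors of $Z \to \overline Z$ do not meet $C$, so the second claim follows from Lemma \ref{geometry}.
\end{proof}

Let $Y \to Z$ be the blow up along $C$, with exceptional divisor $\mathrm{pr}\colon E \to C$. The pullback of $H$ to $Y$ is nef. Set $\eta = H - E$. The strict transforms of the $n-1$ divisors cutting out $C$ all have class $\eta$, and they have no common point. Every curve in $Y$ thus fails to lie in one of them. Hence
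\begin{equation} \label{eta}
\eta \text{ is nef} \qquad \text{and} \qquad \eta^{n-1} \equiv 0.
\end{equation}
We pair divisor classes on $Y$ by
\[(D_1,D_2) := D_1 \cdot D_2 \cdot \eta^{n-2}.\]
By \eqref{eta}, we have $(E,D) = (H,D)$ for every $D$. If $D_1$ and $D_2$ are pulled back from $Z$, then $D_1 \cdot D_2 \cdot E = 0$ because $E$ maps to a curve. For such classes,
\begin{equation} \label{pulled}
(D_1,D_2) = D_1 \cdot D_2 \cdot H^{n-2} \qquad \text{and} \qquad (D_1,H) = \deg D_1|_C.
\end{equation}
In particular, $(H,H) = (H,E) = (E,E) = k$.

Since $\eta$ is not ample, we also use perturbations of this pairing. Fix an ample class $\omega$ on $Y$. For $s > 0$, put $\eta_s = \eta + s\omega$ and $(D_1,D_2)_s = D_1 \cdot D_2 \cdot \eta_s^{n-2}$. By the Hodge index theorem, $(\ ,\ )_s$ is non-degenerate with exactly one positive eigenvalue. For small $s$ we have $(H,H)_s > 0$, so $(D,D)_s(H,H)_s \leq (D,H)_s^2$. In the limit we obtain
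\begin{equation} \label{hodge}
k\,(D,D) \leq (D,H)^2 \qquad \text{for all } D.
\end{equation}
The next lemma sharpens this inequality.

\begin{Lemma} \label{index}
Let $D = \gamma^*M + \Gamma - aE$, with $M$ and $\Gamma$ as in Lemma \ref{pic}, and write $(D,H) = kt$. Then $(D,D) \leq k(t^2 - \|M\|^2)$.
\end{Lemma}
\begin{proof}
Write $M \equiv \rho^*\beta$ and consider the class $u = \beta - (\tr M)H$ on $X^{(n)}$. The classes $H^{n-1}$ and $H^{n-2}$ are represented by $X$ and $X^{(2)}$. Poincar\'e's formula \cite[\S I.5]{ACGH} gives
\[H^n = 1, \qquad \beta \cdot H^{n-1} = \sum \beta_i, \qquad \beta^2 \cdot H^{n-2} = 2\sum_{i<j}\beta_i\beta_j.\]
Pulling back to $Y$ and using \eqref{pulled}, we find
\[(u,H) = (u,E) = 0 \qquad \text{and} \qquad (u,u) = -k\|M\|^2.\]
The push forward of $\Gamma$ to $X^{(n)}$ is a combination of the $H_{a_i}$, so it is numerically a multiple of $H$. By the projection formula, $(u,\Gamma) = 0$. Hence $D - u = (\tr M)H + \Gamma - aE$ is orthogonal to $u$, and $(D-u,H) = kt$. Applying \eqref{hodge} to $D-u$ gives
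\[(D,D) = (D-u,D-u) + (u,u) \leq kt^2 - k\|M\|^2. \qedhere\]
\end{proof}

\section{Instability} \label{instability}

We use Bogomolov's inequality in the following form.

\begin{theorem}[see Thm.~7.3.1 of \cite{HL}] \label{bog}
Let $\E$ be a rank $2$ vector bundle on a smooth complex projective variety of dimension $n \geq 2$. If $\E$ is slope semistable with respect to an ample divisor $\omega$, then $(c_1(\E)^2 - 4c_2(\E)) \cdot \omega^{n-2} \leq 0$.
\end{theorem}

Let $L$ be a base point free line bundle on $C$ of degree $0 < d < k/4$, and choose two sections that generate it. They define a surjection from $\O_Y^{\oplus 2}$ to the line bundle $\mathrm{pr}^*L$ on $E$. The kernel is locally free of rank $2$. Let $\E$ be its dual, and let
\[\phi\colon \O_Y^{\oplus 2} \to \E\]
be the dual of the inclusion. This map is an isomorphism away from $E$. On $E$, its kernel is the subbundle $\mathrm{pr}^*L^{-1} \subset \O_E^{\oplus 2}$, so $\phi|_E$ factors through the quotient $\mathrm{pr}^*L$.

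We have $c_1(\E) = E$. The image under $\phi$ of a general constant section vanishes exactly along the fibers of $\mathrm{pr}$ over a member of the pencil. The class $\eta$ restricts to the hyperplane class on each of these $d$ fibers. Therefore
\begin{equation} \label{chern}
c_1(\E)^2 \cdot \eta^{n-2} = k \qquad \text{and} \qquad c_2(\E) \cdot \eta^{n-2} = d.
\end{equation}

\begin{Lemma} \label{quotient}
There is a divisor $D$ on $Y$ and a non-zero map $\E \to \O_Y(D)$ such that
\[(D,H) < k/2 \qquad \text{and} \qquad (D,H) - d \leq (D,D).\]
\end{Lemma}
\begin{proof}
Since $k > 4d$, we can choose a rational $s_0 > 0$ such that $(c_1(\E)^2 - 4c_2(\E)) \cdot \eta_s^{n-2} > 0$ for all $0 \leq s \leq s_0$. By Theorem \ref{bog}, $\E$ is unstable with respect to $\eta_{s_0}$. A saturated destabilizing subsheaf is reflexive of rank $1$, hence invertible. We obtain an exact sequence
\[0 \to \O_Y(E-D) \to \E \to \mathcal{I}_W(D) \to 0,\]
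where $W$ is empty or of pure codimension $2$, and where $\zeta = E - 2D$ satisfies $\zeta \cdot \eta_{s_0}^{n-1} > 0$. From this sequence,
\begin{equation} \label{c2}
c_2(\E) = (E-D) \cdot D + [W] \qquad \text{and} \qquad \zeta^2 = c_1(\E)^2 - 4c_2(\E) + 4[W].
\end{equation}
Intersecting the first equation with the power $\eta^{n-2}$ of a nef class gives $d \geq (D,H) - (D,D)$.

The second equation shows that $(\zeta,\zeta)_s > 0$ for $0 \leq s \leq s_0$. For $s > 0$, the Hodge index theorem then forbids $(\zeta,\eta_s)_s = 0$. By continuity, $(\zeta,\eta_s)_s > 0$ for all $0 < s \leq s_0$. Thus $\zeta$ lies in the half of the positive cone of $(\ ,\ )_s$ that contains the ample classes. The nef class $H$ lies in the closure of the same half, so $(\zeta,H)_s \geq 0$. In the limit, $(\zeta,H) \geq 0$. Equality is impossible by \eqref{hodge}, because $(\zeta,\zeta) > 0$. Since $(\zeta,H) = k - 2(D,H)$, the proof is complete.
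\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be as in Lemma \ref{quotient} and write $(D,H) = kt$, so $t < 1/2$. By Lemma \ref{pic}, $D \sim D_0 - aE$, where $D_0 = \gamma^*M + \Gamma$ is pulled back from $Z$.

Composing $\phi$ with the map of Lemma \ref{quotient} gives a non-zero map $\O_Y^{\oplus 2} \to \O_Y(D)$. If it vanished along $E$, then $D - E$ would be effective. As $H$ and $\eta$ are nef, this would give $kt - k = (D-E,H) \geq 0$, which is false. Restricting to $E$, we therefore obtain a non-zero map
\[\mathrm{pr}^*L \to \O_E(D) = \mathrm{pr}^*\O_C(D_0) \otimes \O_E(-aE).\]
It follows that $a \geq 0$. By Lemma \ref{geometry}, the conormal bundle of $C$ in $Z$ is $\bigoplus_j f^*\O_X(-p_j)$. Pushing forward to $C$ gives a non-zero map
\[L \to \O_C(D_0) \otimes \Sym^a\Big(\bigoplus_j f^*\O_X(-p_j)\Big).\]
One of its components is a non-zero map from $L$ to a line bundle
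\[N = \O_C(D_0) \otimes f^*\O_X(-p_{j_1} - \cdots - p_{j_a}).\]
Thus $L \cong N(-B)$ with $B$ effective.

The bundle $f^*\O_X(a_1 - p_j)$ is the pullback of an element of $\Pic^0(A)$. After tensoring $M$ with such elements, Lemma \ref{pic} shows that $N = N(M,c)$ for some $c$. By \eqref{pulled},
\[\deg N = \deg D_0|_C - ak = (D,H) = kt,\]
so $t = t(M,c)$. Lemmas \ref{quotient} and \ref{index} now give
\[\deg B = kt - d \leq (D,D) \leq k(t^2 - \|M\|^2).\]

Since $\deg B \geq 0$ and $kt \geq d > 0$, this implies $\|M\| \leq t$. It also implies $d \geq kt(1-t)$. If $d < k\epsilon(1-\epsilon)$, we conclude that $\|M\| \leq t < \epsilon$. Lemma \ref{sections} then identifies $H^0(C,N)$ with $\Theta(M,c)$, which proves the last assertion.
\end{proof}

\section{Exact gonality} \label{exactness}

In this section $X = \pp^1$, so $\epsilon = 1/2$. A pencil can beat all the monomials only if three monomials fit in nearly the same degree as two.

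\begin{Lemma} \label{gap}
Suppose $\lambda_1 < 1/4$, and suppose that either $\lambda_2 \geq 1/2$ or $\lambda_2(1-\lambda_2) > \lambda_1$. Then $\gon(C) = k\lambda_1$, and each pencil of that degree is given by a monomial.
\end{Lemma}
\begin{proof}
A pencil of least degree $d$ is base point free, and $d \leq k\lambda_1 < k/4$. By Theorem \ref{main}, it is cut out by elements of a space $\Theta(M,c)$ with $t < 1/2$ and $t(1-t) \leq d/k \leq \lambda_1$. The hypothesis forces $t < \lambda_2$. Hence $\Theta(M,c)$ is spanned by two monomials, and the pencil is given by their ratio.
\end{proof}

\begin{Example} \label{second}
We return to the curve of Example \ref{first}. The lattice $101\Lambda$ consists of the $w \in \zz^4$ with sum zero such that $w_2 \equiv 5w_1$ and $w_3 \equiv 5w_2$ modulo $101$. A monomial of degree at most $27$ has all $|w_i| \leq 27$. Running through $w_1 = 1,\ldots,27$, one finds that up to sign the non-zero such vectors are
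\[(20,-1,-5,-14), \quad (4,20,-1,-23), \quad (16,-21,-4,9), \quad (3,15,-26,8).\]
Their degrees are $20$, $24$, $25$, and $26$, so $\lambda_1 = 20/101$.

A triple in $101\Lambda$ of width at most $27$ would have all its differences in this list, up to sign. The only relation available is that the first vector is the sum of the second and third. The two resulting triples, up to translation, have widths $29$ and $40$. Hence $\lambda_2 \geq 28/101$. Since $28 \cdot 73 > 20 \cdot 101$, Lemma \ref{gap} shows that the gonality is $20$ and that the $g^1_{20}$ is unique.
\end{Example}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $m = b-1 \geq 2$ be the rank of $\Lambda_0$. All implied constants depend only on $b$, and we may assume that $k$ is large. A type is a non-zero element of $\Lambda_0/k\Lambda_0$. If $w \in \Lambda_0$ lifts it, then $\Lambda = \Lambda_0 + \zz \cdot w/k$, whatever the positions of the branch points. Each such lattice comes from exactly $k-1$ types, and there are $k^{m-1} + O(k^{m-2})$ of these lattices. We count those for which Lemma \ref{gap} does not apply.

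By Minkowski's theorem, $\lambda_1 = O(k^{-1/m})$, so $\lambda_1 < 1/4$. If the lemma does not apply, then $\lambda_2 < 1/2$ and $\lambda_2(1-\lambda_2) \leq \lambda_1$. Therefore
\[\lambda_2 \leq 2\lambda_1 \qquad \text{and} \qquad \lambda_2 - \lambda_1 \leq \lambda_2^2 \leq 4\lambda_1^2.\]
Let $\{u,u',u''\} \subset \Lambda$ be a triple of width $\lambda_2$, labeled so that the first coordinates satisfy $u_1 \leq u_1' \leq u_1''$. Removing $u$ lowers the width by at least $u_1' - u_1$, and leaves a pair of width at least $\lambda_1$. Thus $v = u' - u$ is a non-zero vector of $\Lambda$ with
\[|v_1| \leq 4\lambda_1^2 = O(k^{-2/m}) \qquad \text{and} \qquad |v_i| \leq 2\lambda_1 = O(k^{-1/m}) \quad \text{for all } i.\]
In particular $v \notin \Lambda_0$. Since $k$ is prime, $\Lambda = \Lambda_0 + \zz v$, so $v$ determines $\Lambda$.

The integer vector $kv$ is determined by its first $m$ coordinates. The number of possibilities is therefore
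\[O\big(k^{1-2/m} \cdot k^{(m-1)(1-1/m)}\big) = O\big(k^{m-1-1/m}\big).\]
This is a proportion $O(k^{-1/m})$ of all the lattices, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} D.~Abramovich, \textit{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20, 1005--1011.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris, \textit{Geometry of Algebraic Curves, Volume I}, Springer, 1985.

\bibitem{CC} W.~Castryck and F.~Cools, \textit{Linear pencils encoded in the Newton polygon}, Int. Math. Res. Not. (2017), no.~10, 2998--3049.

\bibitem{EHK} J.~Ellenberg, C.~Hall, and E.~Kowalski, \textit{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem{HLU} J.~Hotchkiss, C.~C.~Lau, and B.~Ullery, \textit{The gonality of complete intersection curves}, J. Algebra \textbf{560} (2020), 579--608.

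\bibitem{HL} D.~Huybrechts and M.~Lehn, \textit{The Geometry of Moduli Spaces of Sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{JR} D.~Jensen and D.~Ranganathan, \textit{Brill-Noether theory for curves of a fixed gonality}, Forum Math. Pi \textbf{9} (2021), e1.

\bibitem{Ka} R.~Kawaguchi, \textit{The gonality and the Clifford index of curves on a toric surface}, J. Algebra \textbf{449} (2016), 660--686.

\bibitem{La} R.~Lazarsfeld, \textit{Lectures on linear series}, in Complex Algebraic Geometry (Park City, 1993), IAS/Park City Math. Ser. \textbf{3}, Amer. Math. Soc., 1997, 161--219.

\bibitem{LY} P.~Li and S.-T.~Yau, \textit{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{Pf} N.~Pflueger, \textit{Brill-Noether varieties of $k$-gonal curves}, Adv. Math. \textbf{312} (2017), 46--63.

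\bibitem{Re} I.~Reider, \textit{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem{Sc} I.~Schwarz, \textit{Brill-Noether theory for cyclic covers}, J. Pure Appl. Algebra \textbf{221} (2017), 2420--2430.

\bibitem{Se} J.-P.~Serre, \textit{Algebraic Groups and Class Fields}, Graduate Texts in Mathematics \textbf{117}, Springer, 1988.

\end{thebibliography}
\end{document}
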